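\documentclass[12pt]{article}

\usepackage{indentfirst}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{dfn}{Definition}[section]
\newtheorem{theorem}[dfn]{Theorem}
\newtheorem{lemma}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{corollary}[dfn]{Corollary}
\newtheorem{question}[dfn]{Question}
\newenvironment{pf}{\noindent{\bf Proof.}}
{\enspace\vrule height5pt depth0pt width5pt\par\medskip}

\def\F{{\mathcal F}}
\def\R{{\mathcal R}}
\def\U{{\mathcal U}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Asymptotic dimension of graphs excluding a fat minor: the optimal bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A fat minor is a minor whose parts are far from each other except where they are required to meet.
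Liu proved that every class of graphs excluding a minor has asymptotic dimension at most 2.
For classes that only exclude a graph $H$ as a fat minor, Hickingbotham, Illingworth, Micek and Walczak recently obtained the bound $2^{\lvert V(H) \rvert}-1$.

We lower their bound to 2, for both the asymptotic dimension and the Assouad--Nagata dimension.
This is optimal for every non-planar $H$, and it answers a question of Bonamy, Bousquet, Esperet, Groenland, Liu, Pirot and Scott.
The same bound follows for graphs excluding an induced minor, for region intersection graphs over a proper minor-closed class, and for every contraction-closed class of finite asymptotic dimension.
Our main tool is a dimension reduction theorem: if the dimension of a class stays finite when arbitrary connected sets are turned into cliques, then it is at most 2.
Its proof is elementary and adapts ideas of Bing and Kelley from continuum theory.
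\end{abstract}

\section{Introduction} \label{sec:intro}

Asymptotic dimension, due to Gromov \cite{g}, is the large-scale counterpart of covering dimension (see \cite{bd}).
A function $f:{\mathbb R}^+ \rightarrow {\mathbb R}^+$ is an {\it $n$-dimensional control function} of a metric space if for every $r>0$ there are collections $\U_1,\dots,\U_{n+1}$ of subsets such that
\begin{itemize}
\item the members of $\U_1 \cup \dots \cup \U_{n+1}$ cover the space,
\item points in distinct members of the same $\U_i$ are at distance greater than $r$, and
\item every member of every $\U_i$ has diameter at most $f(r)$.
\end{itemize}
We regard a graph $G$ as the set $V(G)$ with the shortest-path distance $\dist_G$.
The {\it asymptotic dimension} of a class of graphs is the least $n$ for which its members share an $n$-dimensional control function.
The {\it Assouad--Nagata dimension} is defined in the same way, with the control function required to have the form $f(r)=cr$.
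So it is at least the asymptotic dimension.
Graphs are finite unless we say otherwise.

Answering a question of Fujiwara and Papasoglu \cite{fp}, Liu \cite{l1} proved that the class of $H$-minor free graphs has asymptotic dimension at most 2 for every graph $H$; see also \cite{bbeglps}.
Liu \cite{l2} and Distel \cite{di} later proved the same bound for the Assouad--Nagata dimension.
These proofs rest on the graph minor structure theorem of Robertson and Seymour.

Asymptotic dimension ignores what happens at small scales, so one expects that only minors visible at a large scale should matter.
Call a set $P \subseteq V(G)$ {\it connected} if it is non-empty and $G[P]$ is connected.
For a positive integer $d$, a {\it $d$-fat model} of $H$ in $G$ is a family $(M_z: z \in V(H) \cup E(H))$ of connected sets in $G$ such that
\begin{itemize}
\item $M_v \cap M_e \neq \emptyset$ whenever the vertex $v$ is an end of the edge $e$, and
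\item $\dist_G(M_z,M_{z'}) \geq d$ for all other pairs of distinct $z,z' \in V(H) \cup E(H)$.
\end{itemize}
If such a model exists, then $H$ is a {\it $d$-fat minor} of $G$.
Each $M_{uv}$ can be shrunk to a path from $M_u$ to $M_v$, which gives the other common form of the definition.
Bonamy, Bousquet, Esperet, Groenland, Liu, Pirot and Scott asked the following.

\begin{question}[\cite{bbeglps}] \label{question_fat}
Is there an absolute constant $M$ such that for every graph $H$ and positive integer $d$, the class of graphs with no $d$-fat $H$-minor has asymptotic dimension at most $M$?
\end{question}

This cannot be reduced to the minor-free case by a quasi-isometry, since a class excluding a fat minor need not be quasi-isometric to any class excluding a minor \cite{ad} (see also \cite{dhim}).
Hickingbotham \cite{h} obtained the bound 2 for hereditary classes of bounded maximum degree that exclude a fat minor.
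The best general result is a recent theorem of Hickingbotham, Illingworth, Micek and Walczak, which confirms a conjecture of Georgakopoulos and Papasoglu \cite{gp}.

\begin{theorem}[\cite{himw}] \label{himw}
For every graph $H$ and positive integer $d$, the class of graphs with no $d$-fat $H$-minor has Assouad--Nagata dimension at most $2^{\lvert V(H) \rvert}-1$.
\end{theorem}

Our main result answers Question \ref{question_fat} with $M=2$.

\begin{theorem} \label{fat_intro}
For every graph $H$ and positive integer $d$, the class of graphs with no $d$-fat $H$-minor has Assouad--Nagata dimension at most 2, and hence asymptotic dimension at most 2.
\end{theorem}

Every fat minor is a minor, so Theorem \ref{fat_intro} contains the bounds for $H$-minor free graphs mentioned above.
For the same reason it is optimal whenever $H$ is non-planar, as planar grids have asymptotic dimension 2 \cite{g}.
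We leave open whether 2 can be replaced by 1 when $H$ is planar, as it can for ordinary minors \cite{l1}.

An {\it induced minor} of $G$ is a graph obtained from $G$ by deleting vertices and contracting edges.
Classes excluding an induced minor may contain all complete graphs, but they exclude a 2-fat minor.

\begin{corollary} \label{induced_intro}
For every graph $H$, the class of graphs with no induced minor isomorphic to $H$ has Assouad--Nagata dimension at most 2.
\end{corollary}

A {\it region intersection graph over} a graph $G_0$ is the intersection graph of a family of connected sets in $G_0$.
Those over planar graphs are the string graphs, which have asymptotic dimension 2 by a theorem of Davies \cite{da}.
For general minor-closed classes, the following bound was known.

\begin{theorem}[{\cite[Theorem 1.3]{abddmrw}}] \label{rig_known}
For every integer $t \geq 2$, the class of region intersection graphs over $K_t$-minor free graphs has asymptotic dimension at most $2^{t-2}-1$.
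\end{theorem}

Here too we remove the dependence on the excluded minor.

\begin{corollary} \label{rig_intro}
For every integer $t \geq 2$, the class of region intersection graphs over $K_t$-minor free graphs has Assouad--Nagata dimension at most 2.
\end{corollary}

For classes closed under contraction we obtain a characterization.
It shows that the asymptotic dimension of such a class is 0, 1, 2 or infinite.

\begin{corollary} \label{gap_intro}
For a class $\F$ of graphs closed under contracting edges, the following are equivalent.
\begin{enumerate}
\item $\F$ has finite asymptotic dimension.
\item There are $H$ and $d$ such that no member of $\F$ has a $d$-fat $H$-minor.
\item $\F$ has Assouad--Nagata dimension at most 2.
\end{enumerate}
\end{corollary}

Theorem \ref{fat_intro} also passes to locally finite graphs, and so to Cayley graphs of finitely generated groups.

\begin{corollary} \label{infinite_intro}
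Let $G$ be a connected, locally finite, infinite graph whose Assouad--Nagata dimension is greater than 2.
Then every finite graph is a $d$-fat minor of $G$ for every $d$.
\end{corollary}

All these results come from one theorem that does not mention minors.
We state it in terms of colorings.
The {\it weak diameter in $G$} of a set of vertices is the largest distance in $G$ between two of its elements.
For a positive integer $r$, the {\it power} $G^r$ is the graph on $V(G)$ in which distinct vertices are adjacent if their distance in $G$ is at most $r$.
For $X \subseteq V(G)$, an {\it $(m,r,D)$-coloring of $X$ in $G$} is a map from $X$ to $[m]=\{1,\dots,m\}$ such that every monochromatic component of $G^r[X]$ has weak diameter in $G$ at most $D$.
When $X=V(G)$, we call it an {\it $(m,r,D)$-coloring of $G$}.

Given a family $\R$ of connected sets in $G$, the {\it completion of $G$ by $\R$} is obtained from $G$ by adding the edges needed to make each member of $\R$ a clique.
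The members of $\R$ may overlap, and $\R$ may be empty.
We say that $G$ is {\it $(k,N)$-robust} if every completion of $G$ has a $(k,1,N)$-coloring.
Here weak diameter is measured in the completion.

\begin{theorem} \label{reduction_intro}
For any positive integers $k$ and $N$, there is a positive integer $c$ such that every $(k,N)$-robust graph has a $(3,r,cr)$-coloring for every positive integer $r$.
\end{theorem}

The proof of Theorem \ref{reduction_intro} is self-contained and uses no structure theory.
To deduce Theorem \ref{fat_intro}, we use Theorem \ref{himw} as a black box that supplies some finite $k$ and $N$.
Corollary \ref{rig_intro} needs only Theorem \ref{rig_known} in its place.

\section{Outline of the proof and of the paper} \label{sec:sketch}

\subsection{The topological model}

A continuum is {\it hereditarily indecomposable} if any two intersecting subcontinua are nested.
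Bing \cite{b} constructed separators whose components are hereditarily indecomposable, and it follows that every continuum of dimension at least 3 contains a hereditarily indecomposable continuum of dimension at least 2.
By an argument of Kelley \cite{k}, collapsing all subcontinua of a fixed small size in such a continuum gives an infinite-dimensional space.
So a continuum whose dimension cannot be made infinite by collapsing connected sets has dimension at most 2.

We carry out a finite version of this argument, with completions in the role of quotients.
The constants must not depend on the graph, which may have unbounded degree and diameter.
To arrange this, we use the hypothesis twice.
The first use gives a slowly varying map $\varphi$ from $V(G)$ to the fixed cube $[0,1]^k$ such that connected sets with small image have bounded weak diameter.
We then measure size and nestedness only through $\varphi$.
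This map and other preliminaries are in Section \ref{sec:color}.

\subsection{Finding and coloring separators}

In Section \ref{sec:crooked} we separate any two distant sets by a set $X$ whose neighborhood is {\it crooked}: any two intersecting connected subsets have almost nested images.
The separator is obtained by folding a slab a bounded number of times.

In Section \ref{sec:two} we color $X$ with two colors.
We turn all connected subsets of $X$ up to a certain size into cliques, and apply the hypothesis a second time, to this completion.
By crookedness, sets of nearly the threshold size have almost the same image whenever they are close in the completion.
This lets us mark a small part of each such set in a coordinated way, so that the marked vertices form only small components.
The unmarked vertices also form only small components, since a large one would contain a set of nearly the threshold size.

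\subsection{Using the separators}

In Section \ref{sec:glue} we combine $k$ such separators, taken at increasing scales.
Their union can still be colored with two colors, and one more color suffices for its complement.
This proves Theorem \ref{reduction_intro}.
The remaining results of Section \ref{sec:intro} are derived in Section \ref{sec:app}.

\section{Weak diameter colorings and robust graphs} \label{sec:color}

For $S \subseteq V(G)$, we write $N_G^{\leq a}[S]$ for the set of vertices at distance at most $a$ from $S$.
The distance between two sets that are not joined by a path is infinite.

We use the following standard facts without further comment (compare \cite{l1}).
For a positive integer $r$, the monochromatic components of $G^r$ under an $(m,r,D)$-coloring, grouped by color, form collections $\U_1,\dots,\U_m$ as in the definition of a control function with $f(r)=D$.
Conversely, given such collections, assigning to each vertex an index $i$ for which $\U_i$ covers it gives an $(m,r,D)$-coloring.
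An $(m,r,D)$-coloring remains one if we decrease $r$, increase $D$ or restrict it to a subset.
Finally, an $(m,1,D)$-coloring of $X$ in $G^r$ is an $(m,r,Dr)$-coloring of $X$ in $G$.

\begin{lemma} \label{near_class}
Let $q \geq r$ be positive integers, and let $S$ be a color class of a $(k,3q,D)$-coloring of $G$.
If $P \subseteq N_G^{\leq q}[S]$ is connected in $G^r$, then $P$ has weak diameter in $G$ at most $D+2q$.
\end{lemma}

\begin{pf}
For each $x \in P$, choose $\pi(x) \in S$ with $\dist_G(x,\pi(x)) \leq q$.
If $x,y \in P$ are adjacent in $G^r$, then $\dist_G(\pi(x),\pi(y)) \leq 2q+r \leq 3q$.
So $\pi(P)$ lies in one component of $G^{3q}[S]$ and has weak diameter at most $D$.
The bound follows.
\end{pf}

The next lemma is the usual argument behind the finite union theorem for asymptotic dimension (see \cite{bd}).

\begin{lemma} \label{union}
Let $D$ be a nonnegative integer.
If $X$ has an $(m,r,D)$-coloring in $G$ and $X'$ has an $(m,D+2r,D')$-coloring in $G$, then $X \cup X'$ has an $(m,r,D'+2D+2r)$-coloring in $G$.
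\end{lemma}

\begin{pf}
Use the second coloring on $X'$ and the first on $X-X'$.
Let $P$ be the vertex set of a monochromatic component of $G^r[X \cup X']$.
Every component of $G^r[P-X']$ has weak diameter at most $D$, so we may assume that $P \cap X' \neq \emptyset$.
Then every vertex of $P$ is within distance $D+r$ of $P \cap X'$.
Along any path in $G^r[P]$, successive vertices of $X'$ are at distance at most $D+2r$ in $G$.
Hence $P \cap X'$ lies in one monochromatic component of $G^{D+2r}[X']$, and $P$ has weak diameter at most $D'+2(D+r)$.
\end{pf}

\begin{lemma} \label{robust_power}
Let $G$ be $(k,N)$-robust, and let $\ell$ be a positive integer.
\begin{enumerate}
\item Every completion of $G$, including $G$ itself, has a $(k,\ell,N\ell)$-coloring.
\item $G^\ell$ is $(k,3N)$-robust.
\end{enumerate}
\end{lemma}

\begin{pf}
Let $\Gamma$ be the completion of $G$ by $\R$.
We may assume that $\R$ contains every edge of $G$, viewed as a set of two vertices.
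Consider all sets $R_1 \cup \dots \cup R_j$, where $1 \leq j \leq \ell$, each $R_i \in \R$, and consecutive sets intersect.
These sets are connected in $G$, and two distinct vertices lie in a common one if and only if their distance in $\Gamma$ is at most $\ell$.
So $\Gamma^\ell$ is a completion of $G$ and has a $(k,1,N)$-coloring.
This gives Statement 1.

Now let $\Gamma$ be the completion of $G^\ell$ by a family $\R$ of connected sets in $G^\ell$.
We may assume that $\R$ contains every edge of $G^\ell$.
The sets $N_G^{\leq \ell}[R]$ with $R \in \R$ are connected in $G$; let $\Gamma'$ be the completion of $G$ by them.
Then $\Gamma \subseteq \Gamma' \subseteq \Gamma^3$, so a $(k,1,N)$-coloring of $\Gamma'$ is a $(k,1,3N)$-coloring of $\Gamma$.
This gives Statement 2.
\end{pf}

We equip $[0,1]^k$ with the maximum norm $\|\cdot\|$.
A map $\varphi:V(G) \rightarrow [0,1]^k$ is {\it $\lambda$-Lipschitz} if $\|\varphi(x)-\varphi(y)\| \leq \lambda$ for every edge $xy$ of $G$.

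\begin{lemma} \label{light}
Let $G$ be $(k,N)$-robust, and let $L$ be a positive integer.
There is a $(1/L)$-Lipschitz map $\varphi:V(G) \rightarrow [0,1]^k$ such that every connected set $P$ with $\diam\varphi(P)<1$ has weak diameter in $G$ at most $(3N+2)L$.
\end{lemma}

\begin{pf}
By Lemma \ref{robust_power}, $G$ has a $(k,3L,3NL)$-coloring; let $V_1,\dots,V_k$ be its color classes.
Let the $i$-th coordinate of $\varphi(x)$ be $\min\{1,\dist_G(x,V_i)/L\}$.
This map is $(1/L)$-Lipschitz.
Let $P$ be connected with $\diam\varphi(P)<1$, and choose $i$ with $P \cap V_i \neq \emptyset$.
The $i$-th coordinate vanishes somewhere on $P$, so it is less than 1 everywhere on $P$.
Thus $P \subseteq N_G^{\leq L}[V_i]$, and Lemma \ref{near_class} applies with $q=L$ and $r=1$.
\end{pf}

\section{Crooked sets} \label{sec:crooked}

The results of this section hold for all graphs.
They are discrete versions of Bing's construction \cite{b}.
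The first lemma folds the gap between two sets $A$ and $B$ into the shape of the letter Z.

\begin{lemma} \label{fold}
Let $t$ be a positive integer, and let $A,B,U,W \subseteq V(G)$ satisfy $\dist_G(A,B) \geq 3t$ and $\dist_G(U,W) \geq t$.
Then there are sets $A' \supseteq A$ and $B' \supseteq B$ such that
\begin{itemize}
\item $\dist_G(A',B') \geq t$, and
\item for every walk $x_0x_1\dots x_n$ in $G-(A' \cup B')$ with $x_0 \in U$ and $x_n \in W$, there are indices $i<j$ with $\dist_G(x_i,W)<t$ and $\dist_G(x_j,U)<t$.
\end{itemize}
\end{lemma}

\begin{pf}
Write $g(x)=\dist_G(x,A)$, and define
\begin{align*}
A_1&=\{x \in W: g(x) \leq 2t\}, & A_2&=\{x \in V(G): g(x)=2t,\ \dist_G(x,U) \geq t\},\\
B_1&=\{x \in U: g(x) \geq t\}, & B_2&=\{x \in V(G): g(x)=t,\ \dist_G(x,W) \geq t\}.
\end{align*}
Let $A'=A \cup A_1 \cup A_2$ and $B'=B \cup B_1 \cup B_2$.

We have $g=0$ on $A$ and $g \geq t$ on $B'$, so $\dist_G(A,B') \geq t$.
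We have $g \leq 2t$ on $A'$ and $g \geq 3t$ on $B$, so $\dist_G(A',B) \geq t$.
The values of $g$ also give $\dist_G(A_2,B_2) \geq t$.
Since $A_1 \subseteq W$ and $B_1 \subseteq U$, each of the pairs $(A_1,B_1)$, $(A_1,B_2)$ and $(A_2,B_1)$ is at distance at least $t$.
Hence $\dist_G(A',B') \geq t$.

Consider a walk as in the statement.
Since $x_0 \in U-B_1$ and $x_n \in W-A_1$, we have $g(x_0)<t$ and $g(x_n)>2t$.
As $g$ changes by at most 1 along an edge, there are $i<j$ with $g(x_i)=t$ and $g(x_j)=2t$.
The required inequalities follow from $x_i \notin B_2$ and $x_j \notin A_2$.
\end{pf}

Let $\varphi:V(G) \rightarrow [0,1]^k$ and $\eta>0$.
For $P,Q \subseteq V(G)$, write $P \preceq_\eta Q$ if every point of $\varphi(P)$ is at distance at most $\eta$ from some point of $\varphi(Q)$.
A set $Y \subseteq V(G)$ is {\it $(\varphi,\eta)$-crooked} if any two intersecting connected sets $P,Q \subseteq Y$ satisfy $P \preceq_\eta Q$ or $Q \preceq_\eta P$.

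\begin{lemma} \label{crooked}
For any positive integers $k,s$ and real number $\eta>0$, there is an integer $L \geq 1/\eta$ with the following property.
Let $G$ be a graph, let $\varphi:V(G) \rightarrow [0,1]^k$ be $(1/L)$-Lipschitz, and let $A,B \subseteq V(G)$ with $\dist_G(A,B) \geq L$.
Then there is a set $X \subseteq V(G)$ meeting every path from $A$ to $B$ such that $N_G^{\leq s}[X]$ is $(\varphi,\eta)$-crooked.
\end{lemma}

\begin{pf}
Fix a partition of $[0,1]^k$ into finitely many cells of diameter at most $\eta/3$, and let $J$ be the number of ordered pairs of cells.
Put $t_j=3^{J-j}(2s+2)$ for $0 \leq j \leq J$, and let $L$ be an integer with $L \geq \max\{t_0,3t_0/\eta\}$.

Given $G,\varphi,A,B$, let $(U_1,W_1),\dots,(U_J,W_J)$ be the preimages under $\varphi$ of the ordered pairs of cells.
We define sets $A=A_0 \subseteq \dots \subseteq A_J$ and $B=B_0 \subseteq \dots \subseteq B_J$ with $\dist_G(A_j,B_j) \geq t_j$ for every $j$.
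For $j \in [J]$, if $\dist_G(U_j,W_j) \geq t_j$, then obtain $(A_j,B_j)$ by applying Lemma \ref{fold} to $A_{j-1},B_{j-1},U_j,W_j$ with $t=t_j$.
Otherwise let $(A_j,B_j)=(A_{j-1},B_{j-1})$.

Let $X=\{x \in V(G): \dist_G(x,A_J)=s+1\}$ and $Y=N_G^{\leq s}[X]$.
Since $\dist_G(A_J,B_J) \geq 2s+2$, the set $X$ meets every path from $A$ to $B$, and $Y$ is disjoint from $A_J \cup B_J$.

Suppose that $Y$ is not $(\varphi,\eta)$-crooked.
Then there are intersecting connected sets $P,Q \subseteq Y$ and vertices $a \in P$ and $b \in Q$ such that $\varphi(a)$ is at distance more than $\eta$ from $\varphi(Q)$, and $\varphi(b)$ is at distance more than $\eta$ from $\varphi(P)$.
Choose $j$ with $a \in U_j$ and $b \in W_j$.
As $\|\varphi(a)-\varphi(b)\|>\eta$, all $u \in U_j$ and $w \in W_j$ satisfy $\|\varphi(u)-\varphi(w)\|>\eta/3 \geq t_0/L$.
So $\dist_G(U_j,W_j) \geq t_j$, and Lemma \ref{fold} was applied in step $j$.

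Walk inside $P$ from $a$ to a vertex of $P \cap Q$, and then inside $Q$ to $b$.
This walk avoids $A_j \cup B_j$.
So it visits a vertex $y$ with $\dist_G(y,W_j)<t_j$, and later a vertex $y'$ with $\dist_G(y',U_j)<t_j$.
Both $\|\varphi(y)-\varphi(b)\|$ and $\|\varphi(y')-\varphi(a)\|$ are at most $t_j/L+\eta/3<\eta$.
Hence $y \notin P$ and $y' \notin Q$.
But $y \notin P$ means that the walk stays in $Q$ from $y$ onwards, a contradiction.
\end{pf}

\section{Coloring crooked sets} \label{sec:two}

We now show that crooked sets in robust graphs need only two colors.
This is our counterpart of Kelley's argument \cite{k}.
The function $\mu$ in the proof is a finite substitute for a Whitney map \cite{w}, and the labels come from the standard device of barycentrically subdividing the nerve of a cover.

\begin{lemma} \label{two_color}
For any positive integers $k$ and $N$, there are a positive integer $s$ and a real number $\eta>0$ with the following property.
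Let $G$ be $(k,N)$-robust, let $\varphi:V(G) \rightarrow [0,1]^k$ be $\eta$-Lipschitz, and let $X \subseteq V(G)$ be such that $N_G^{\leq s}[X]$ is $(\varphi,\eta)$-crooked.
Then there is a set $S \subseteq X$ such that $\diam\varphi(P) \leq 1/2$ for every connected set $P$ contained in $S$ or in $X-S$.
\end{lemma}

\begin{pf}
We fix the following, all depending only on $k$ and $N$.
\begin{itemize}
\item Let $\theta=2^{-k-7}$.
\item Let $Z$ be the finite set of points of $[0,1]^k$ whose coordinates are multiples of $\theta$.
\item Let $\ell=4k+1$ and $s=N\ell+4k$.
\item Let $\eta=\theta/(4(s+2)\lvert Z \rvert)$. In particular, $\eta \leq \theta \leq 2^{-8}$.
\end{itemize}
Let $G,\varphi,X$ be as in the statement, and let $Y=N_G^{\leq s}[X]$.
For a non-empty set $P \subseteq V(G)$ and $z \in Z$, define
\[
\osc_z(P)=\max_{x \in P}\|\varphi(x)-z\|-\min_{x \in P}\|\varphi(x)-z\|,
\]
and let
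\[
\mu(P)=\diam\varphi(P)+\frac{1}{\lvert Z \rvert}\sum_{z \in Z}\osc_z(P).
\]
No term of $\mu(P)$ decreases when $P$ is enlarged.
By the triangle inequality,
\begin{equation} \label{eq:mu}
\diam\varphi(P) \leq \mu(P) \leq 2\diam\varphi(P).
\end{equation}

\medskip
\noindent{\bf Claim 1:} Let $\emptyset \neq P \subseteq Q \subseteq V(G)$.
\begin{enumerate}
\item[(a)] If $Q \preceq_\eta P$, then $\mu(Q) \leq \mu(P)+4\eta$.
\item[(b)] If $\mu(Q) \leq \mu(P)+\theta/\lvert Z \rvert$, then $Q \preceq_{3\theta} P$.
\end{enumerate}

\noindent{\bf Proof of Claim 1:}
In (a), passing from $P$ to $Q$ increases the diameter of the image by at most $2\eta$, and each $\osc_z$ by at most $2\eta$.

For (b), let $x \in Q$, and choose $z \in Z$ with $\|\varphi(x)-z\| \leq \theta$.
Since every term of $\mu$ is monotone, $\osc_z(Q) \leq \osc_z(P)+\theta$.
The maximum in $\osc_z(Q)$ is at least the one in $\osc_z(P)$, so
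\[
\min_{y \in P}\|\varphi(y)-z\| \leq \min_{y \in Q}\|\varphi(y)-z\|+\theta \leq 2\theta.
\]
Hence some $y \in P$ satisfies $\|\varphi(y)-\varphi(x)\| \leq 3\theta$.
$\Box$

\medskip
Since $Y$ is crooked, Claim 1(a) shows that
\begin{equation} \label{eq:ultra}
\mu(P \cup Q) \leq \max\{\mu(P),\mu(Q)\}+4\eta
\end{equation}
for any two intersecting connected sets $P,Q \subseteq Y$.

Let $\R$ be the family of all connected sets $P \subseteq X$ with $\mu(P) \leq 1/2$, and let $\Gamma$ be the completion of $G$ by $\R$.
The word ``connected'' will continue to refer to $G$.
Call a set $P$ {\it full} if $P \in \R$ and $\mu(P)>1/2-4\eta$.

\medskip
\noindent{\bf Claim 2:} Every connected set $Q \subseteq X$ with $\mu(Q)>1/2$ contains a full set.

\noindent{\bf Proof of Claim 2:}
Build $Q$ from a single vertex by repeatedly adding a neighbor of the current set.
Initially $\mu=0$.
Since $\varphi$ is $\eta$-Lipschitz, each step increases $\mu$ by at most $4\eta$, by Claim 1(a).
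So the last set with $\mu \leq 1/2$ is full.
$\Box$

\medskip
\noindent{\bf Claim 3:} If $P$ and $Q$ are full and $\dist_\Gamma(P,Q) \leq s$, then $Q \preceq_{3\theta} P$.

\noindent{\bf Proof of Claim 3:}
Let $x_0x_1\dots x_n$ be a path in $\Gamma$ from $P$ to $Q$ with $n \leq s$.
For $i \in [n]$, let $R_i=\{x_{i-1},x_i\}$ if $x_{i-1}x_i \in E(G)$, and otherwise let $R_i$ be a member of $\R$ containing $x_{i-1}$ and $x_i$.
Since $x_0 \in X$ and the members of $\R$ lie in $X$, induction gives $\dist_G(x_i,X) \leq i$.
So every $R_i$ is a connected subset of $Y$.
Also $\mu(R_i) \leq 1/2$, because an edge of $G$ has $\mu \leq 2\eta$ by \eqref{eq:mu}.

Consecutive sets in the sequence $P,R_1,\dots,R_n,Q$ intersect.
Let $K$ be the union of these sets.
Applying \eqref{eq:ultra} $n+1$ times and using that $P$ is full, we get
\[
\mu(K) \leq \frac12+4\eta(s+1) \leq \mu(P)+4\eta(s+2)=\mu(P)+\frac{\theta}{\lvert Z \rvert}.
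\]
By Claim 1(b), $K \preceq_{3\theta} P$, and the claim follows since $Q \subseteq K$.
$\Box$

\medskip
By Lemma \ref{robust_power}, $\Gamma$ has a $(k,\ell,N\ell)$-coloring.
Fix one, and call the vertex sets of the monochromatic components of $\Gamma^\ell$ {\it clusters}.
For a full set $P$ and $0 \leq i \leq k$, let $\sigma_i(P)$ be the set of clusters $C$ with $\dist_\Gamma(P,C) \leq 2i$.
As $P$ is a clique of $\Gamma$, any two clusters in $\sigma_k(P)$ are at distance at most $4k+1=\ell$ in $\Gamma$, so distinct ones have distinct colors.
Therefore
\[
\emptyset \neq \sigma_0(P) \subseteq \sigma_1(P) \subseteq \dots \subseteq \sigma_k(P)
\qquad\text{and}\qquad \lvert \sigma_k(P) \rvert \leq k.
\]
So we can choose $i(P) \in \{0,\dots,k-1\}$ with $\sigma_{i(P)}(P)=\sigma_{i(P)+1}(P)$.
We denote this set by $\sigma(P)$ and call it the {\it label} of $P$.

\medskip
\noindent{\bf Claim 4:} Let $P$ and $Q$ be full.
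\begin{enumerate}
\item[(a)] If $\dist_G(P,Q) \leq 1$, then $\sigma(P) \subseteq \sigma(Q)$ or $\sigma(Q) \subseteq \sigma(P)$.
\item[(b)] If $\sigma(P)=\sigma(Q)$, then $Q \preceq_{3\theta} P$.
\end{enumerate}

\noindent{\bf Proof of Claim 4:}
For (a), we may assume that $i(P) \leq i(Q)$.
Every vertex of $P$ is within distance 2 of $Q$ in $\Gamma$, so
\[
\sigma(P)=\sigma_{i(P)}(P) \subseteq \sigma_{i(P)+1}(Q) \subseteq \sigma_{i(Q)+1}(Q)=\sigma(Q).
\]
In (b), some cluster is within distance $2k$ in $\Gamma$ of both $P$ and $Q$.
It has weak diameter in $\Gamma$ at most $N\ell$, so $\dist_\Gamma(P,Q) \leq N\ell+4k=s$, and Claim 3 applies.
$\Box$

\medskip
Let $\Sigma$ be the set of labels of full sets.
For each $\tau \in \Sigma$, fix a full set $P_\tau$ with label $\tau$.

\medskip
\noindent{\bf Claim 5:} There are points $p_\tau \in \varphi(P_\tau)$, for $\tau \in \Sigma$, such that $\|p_\tau-p_{\tau'}\|>7\theta$ whenever $\tau,\tau' \in \Sigma$ and $\tau' \subsetneq \tau$.

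\noindent{\bf Proof of Claim 5:}
We choose the points in order of increasing $\lvert \tau \rvert$.
When we reach $\tau$, there are fewer than $2^k$ points $p_{\tau'}$ with $\tau' \subsetneq \tau$.
Suppose that every point of $\varphi(P_\tau)$ is within distance $7\theta$ of one of them.

Since $\mu(P_\tau)>1/4$, \eqref{eq:mu} gives a coordinate of $\varphi$ whose least and greatest values on $P_\tau$ bound an interval $I$ of length more than $1/8$.
As $P_\tau$ is connected and $\varphi$ is $\eta$-Lipschitz, every point of $I$ is within $\eta \leq \theta$ of a value of this coordinate on $P_\tau$.
So $I$ is covered by fewer than $2^k$ intervals of length $16\theta$.
This is impossible, as $2^k \cdot 16\theta=1/8$.
Hence $p_\tau$ can be chosen.
$\Box$

\medskip
Define
\[
S=\bigcup_{P \text{ full}}\{x \in P: \|\varphi(x)-p_{\sigma(P)}\| \leq 3\theta\}.
\]
If $P$ is full with label $\tau$, then $P_\tau \preceq_{3\theta} P$ by Claim 4(b), so $P$ meets $S$.
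By Claim 2 and \eqref{eq:mu}, every connected set $Q \subseteq X-S$ therefore satisfies $\diam\varphi(Q) \leq \mu(Q) \leq 1/2$.

It remains to consider connected subsets of $S$.
For each $x \in S$, choose a full set containing $x$ whose label $\tau_x$ satisfies $\|\varphi(x)-p_{\tau_x}\| \leq 3\theta$.
If $x,y \in S$ are adjacent in $G$, then one of $\tau_x,\tau_y$ contains the other by Claim 4(a), and $\|p_{\tau_x}-p_{\tau_y}\| \leq 6\theta+\eta \leq 7\theta$.
By Claim 5, $\tau_x=\tau_y$.
So $\tau_x$ is constant on every connected set $Q \subseteq S$, and $\diam\varphi(Q) \leq 6\theta \leq 1/2$.
\end{pf}

\section{Gluing separators} \label{sec:glue}

The previous three sections combine into the following statement.

\begin{lemma} \label{separator}
For any positive integers $k$ and $N$, there are positive integers $L$ and $D$ with the following property.
If $G$ is $(k,N)$-robust and $A,B \subseteq V(G)$ satisfy $\dist_G(A,B) \geq L$, then some set $X \subseteq V(G)$ meets every path from $A$ to $B$ and has a $(2,1,D)$-coloring in $G$.
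\end{lemma}

\begin{pf}
Take $s$ and $\eta$ from Lemma \ref{two_color}, and then $L$ from Lemma \ref{crooked} applied to $k,s,\eta$.
Put $D=(3N+2)L$.

Given $G,A,B$, let $\varphi$ be the $(1/L)$-Lipschitz map from Lemma \ref{light}, and let $X$ be the set from Lemma \ref{crooked}.
Since $1/L \leq \eta$, Lemma \ref{two_color} applies and gives a set $S \subseteq X$.
Give $S$ color 1 and $X-S$ color 2.
The image under $\varphi$ of each monochromatic component of $G[X]$ has diameter at most $1/2$.
By the choice of $\varphi$, the component has weak diameter in $G$ at most $D$.
\end{pf}

We can now prove Theorem \ref{reduction_intro}, which we repeat for convenience.
The argument parallels the classical proof that covering dimension is at most large inductive dimension.

\begin{theorem} \label{reduction}
For any positive integers $k$ and $N$, there is a positive integer $c$ such that every $(k,N)$-robust graph has a $(3,r,cr)$-coloring for every positive integer $r$.
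\end{theorem}

\begin{pf}
Let $L$ and $D$ be given by Lemma \ref{separator} applied to $k$ and $3N$.
Put $a_0=0$, and for $i \in [k]$ put
\[
b_i=a_{i-1}+2, \qquad a_i=Db_i+2a_{i-1}+2.
\]
Then $2=b_1 \leq \dots \leq b_k$.
Let $c=\max\{a_k,(3N+2)Lb_k\}$.

Let $G$ be $(k,N)$-robust, let $r$ be a positive integer, and put $q=Lb_kr$.
By Lemma \ref{robust_power}, $G$ has a $(k,3q,3Nq)$-coloring; let $V_1,\dots,V_k$ be its color classes.
For $i \in [k]$, let $B_i=V(G)-N_G^{\leq q}[V_i]$ and $G_i=G^{b_ir}$.
The graph $G_i$ is $(k,3N)$-robust by Lemma \ref{robust_power}, and $\dist_{G_i}(V_i,B_i) \geq q/(b_ir) \geq L$.
So Lemma \ref{separator} gives a set $X_i$ that meets every path in $G_i$ from $V_i$ to $B_i$ and has a $(2,1,D)$-coloring in $G_i$.
This is a $(2,b_ir,Db_ir)$-coloring of $X_i$ in $G$.

Since $b_ir=a_{i-1}r+2r$, Lemma \ref{union} and induction on $i$, starting with the empty set, show that $X_1 \cup \dots \cup X_i$ has a $(2,r,a_ir)$-coloring in $G$.
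Take such a coloring of $X=X_1 \cup \dots \cup X_k$, and give color 3 to all other vertices.

Let $P$ be the vertex set of a component of $G^r-X$, and choose $i$ with $P \cap V_i \neq \emptyset$.
The set $P$ is connected in $G_i$ and avoids $X_i$, so it avoids $B_i$.
Thus $P \subseteq N_G^{\leq q}[V_i]$.
By Lemma \ref{near_class}, $P$ has weak diameter in $G$ at most $(3N+2)q \leq cr$.
Hence we have a $(3,r,cr)$-coloring of $G$.
\end{pf}

\section{Applications to fat minors and related classes} \label{sec:app}

We first check that completions and powers create no essentially new fat minors.
The statement about powers is known from \cite{dhim}; we include the short proof.

\begin{lemma} \label{fat_closed}
Let $G$ be a graph with no $d$-fat $H$-minor.
Then $G^d$ has no 3-fat $H$-minor, and no completion of $G$ has a $(d+2)$-fat $H$-minor.
\end{lemma}

\begin{pf}
Suppose that $(M_z)$ is a 3-fat model of $H$ in $G^d$.
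The sets $N_G^{\leq \lfloor d/2 \rfloor}[M_z]$ are connected in $G$.
Sets at distance at least 3 in $G^d$ are at distance more than $2d$ in $G$.
So the enlarged sets form a $d$-fat model in $G$, a contradiction.

Suppose that $(M_z)$ is a $(d+2)$-fat model of $H$ in a completion $\Gamma$ of $G$, and put $M'_z=N_\Gamma^{\leq 1}[M_z]$.
Every edge $xy$ of $\Gamma$ lies in a clique of $\Gamma$ that is connected in $G$, and if $x \in M_z$, then this clique is contained in $M'_z$.
Hence $M'_z$ is connected in $G$.
Moreover, $\dist_G(M'_z,M'_{z'}) \geq \dist_\Gamma(M'_z,M'_{z'}) \geq \dist_\Gamma(M_z,M_{z'})-2$.
So $(M'_z)$ is a $d$-fat model in $G$, a contradiction.
\end{pf}

The next theorem contains Theorem \ref{fat_intro} and also describes the dependence on $d$.

\begin{theorem} \label{fat}
For every graph $H$, there is a positive integer $c$ such that for all positive integers $r \geq d$, every graph with no $d$-fat $H$-minor has a $(3,r,cr)$-coloring.
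Consequently, $f(x)=cdx$ is a 2-dimensional control function of every such graph.
\end{theorem}

\begin{pf}
Let $k=2^{\lvert V(H) \rvert}$.
By Theorem \ref{himw}, there is a positive integer $N$ such that every graph with no 5-fat $H$-minor has a $(k,1,N)$-coloring.
Let $c$ be given by Theorem \ref{reduction} applied to $k$ and $N$.

Let $G$ have no $d$-fat $H$-minor, and let $r \geq d$.
Then $G$ has no $r$-fat $H$-minor.
By Lemma \ref{fat_closed}, $G^r$ has no 3-fat $H$-minor, and hence no completion of $G^r$ has a 5-fat $H$-minor.
So $G^r$ is $(k,N)$-robust.
By Theorem \ref{reduction}, it has a $(3,1,c)$-coloring, which is a $(3,r,cr)$-coloring of $G$.

For the last assertion, let $x>0$ be real.
If $x<1$, cover $V(G)$ by singletons.
If $x \geq 1$, use the coloring for $r=\max\{\lfloor x \rfloor,d\}$.
Then $cr \leq cdx$, and every integer greater than $r$ is greater than $x$.
\end{pf}

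For the corollaries it is convenient to make the sets of a model disjoint.
Let $(M_z)$ be a $d$-fat model of $H$ with $d \geq 2$.
For each edge $uv$ of $H$, replace $M_{uv}$ by the set of internal vertices of a shortest path in $G[M_{uv}]$ from $M_u$ to $M_v$.
The resulting sets are connected and pairwise disjoint.
The sets of a vertex and an edge incident with it are at distance 1, and all other pairs are at distance at least $d$.
We call this family the {\it trimmed model}.

\medskip
\noindent{\bf Proof of Corollary \ref{induced_intro}.}
Suppose that $G$ has a 2-fat model of $H$.
Delete the vertices outside the trimmed model, and contract each of its sets to a vertex.
The result is $H$ with every edge subdivided once, so $H$ is an induced minor of $G$.
Hence the graphs in the corollary have no 2-fat $H$-minor, and Theorem \ref{fat} applies.
$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{rig_intro}.}
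Let $\F$ be the class in question.
By Theorem \ref{rig_known}, there are positive integers $k$ and $D$ such that every member of $\F$ has a $(k,2,D)$-coloring.
By Theorem \ref{reduction}, it is enough to show that every $G \in \F$ is $(k,3D)$-robust.

Let $G$ be the intersection graph of connected sets $(S_v: v \in V(G))$ in a $K_t$-minor free graph $G_0$, and let $\Gamma$ be the completion of $G$ by $\R$.
For $R \in \R$, the set $S_R=\bigcup_{v \in R}S_v$ is connected in $G_0$.
So the intersection graph $G'$ of all the sets $S_v$ and $S_R$, with vertex set $V(G) \cup \R$, belongs to $\F$.
Vertices adjacent in $\Gamma$ are at distance at most 2 in $G'$.
Map $V(G')$ to $V(G)$ by fixing $V(G)$ and sending each $R \in \R$ to one of its elements.
Vertices adjacent in $G'$ have images at distance at most 3 in $\Gamma$, so $\dist_\Gamma(x,y) \leq 3\dist_{G'}(x,y)$ for all $x,y \in V(G)$.
Hence a $(k,2,D)$-coloring of $G'$ restricts to a $(k,1,3D)$-coloring of $\Gamma$.
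$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{gap_intro}.}
Statement 2 implies Statement 3 by Theorem \ref{fat}, and Statement 3 implies Statement 1.
Assume Statement 1, and choose positive integers $k$ and $D$ such that every member of $\F$ has a $(k,2,D)$-coloring.
By a theorem of Erd\H{o}s \cite{e}, there is a graph $H$ with girth greater than $2D+1$ and chromatic number greater than $2k$.
Every set of weak diameter at most $D$ in $H$ lies in a ball of radius $D$, and so induces a forest.
A $(k,1,D)$-coloring of $H$ would therefore give a proper $2k$-coloring, so none exists.

Suppose that some $G \in \F$ has a $(D+1)$-fat model of $H$.
Contract each set of the trimmed model to a vertex, keeping the rest of $G$.
Let $G' \in \F$ be the resulting graph, and let $m_z$ be the vertex arising from $z \in V(H) \cup E(H)$.
If $uv \in E(H)$, then $\dist_{G'}(m_u,m_v) \leq 2$.
On a path of length at most $D$ in $G'$, two successive vertices of the form $m_z$ come from sets at distance at most $D$ in $G$, so they represent a vertex and an edge incident with it.
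Hence $\dist_{G'}(m_u,m_v) \leq D$ implies $\dist_H(u,v) \leq D$ for all $u,v \in V(H)$.
So a $(k,2,D)$-coloring of $G'$ induces a $(k,1,D)$-coloring of $H$, a contradiction.
This proves Statement 2.
$\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{infinite_intro}.}
Suppose that $G$ has no $d$-fat $H$-minor for some finite graph $H$ and some $d$.
Let $c$ be as in Theorem \ref{fat}, and let $r \geq d$ be an integer.
Fix a vertex $v$, and let $S_n$ be the finite set $N_G^{\leq n}[\{v\}]$.

Obtain $G_n$ from $G$ by contracting each component of $G-S_{n+cr}$ to a vertex.
This graph is finite, since $G$ is connected and locally finite.
It has no $d$-fat $H$-minor, because the preimage of a $d$-fat model under a contraction is a $d$-fat model.
So $G_n$ has a $(3,r,cr)$-coloring.
Distances of at most $cr$ between vertices of $S_n$ are the same in $G_n$ as in $G$, so this coloring restricts to a $(3,r,cr)$-coloring of $S_n$ in $G$.

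By K\H{o}nig's infinity lemma, some map $V(G) \rightarrow [3]$ restricts to such a coloring on every $S_n$.
Every finite path of $G^r$ lies in some $S_n$, so this map is a $(3,r,cr)$-coloring of $G$.
As in the proof of Theorem \ref{fat}, $G$ has Assouad--Nagata dimension at most 2, a contradiction.
$\Box$

\begin{thebibliography}{99}

\bibitem{abddmrw} T. Abrishami, M. Bria\'{n}ski, J. Davies, X. Du, J. Masa\v{r}\'{i}kov\'{a}, P. Rz\k{a}\.{z}ewski and B. Walczak, {\it Burling graphs in graphs with large chromatic number}, Proc. SODA 2026.

\bibitem{ad} S. Albrechtsen and J. Davies, {\it Counterexample to the conjectured coarse grid theorem}, arXiv:2508.15342.

\bibitem{bd} G. Bell and A. Dranishnikov, {\it Asymptotic dimension}, Topology Appl. 155 (2008), 1265--1296.

\bibitem{b} R. H. Bing, {\it Higher-dimensional hereditarily indecomposable continua}, Trans. Amer. Math. Soc. 71 (1951), 267--273.

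\bibitem{bbeglps} M. Bonamy, N. Bousquet, L. Esperet, C. Groenland, C.-H. Liu, F. Pirot and A. Scott, {\it Asymptotic dimension of minor-closed families and Assouad--Nagata dimension of surfaces}, J. Eur. Math. Soc. 26 (2024), 3739--3791.

\bibitem{da} J. Davies, {\it String graphs are quasi-isometric to planar graphs}, preprint, 2025.

\bibitem{dhim} J. Davies, R. Hickingbotham, F. Illingworth and R. McCarty, {\it Fat minors cannot be thinned (by quasi-isometries)}, Anal. Geom. Metr. Spaces 14 (2026).

\bibitem{di} M. Distel, {\it Proper minor-closed classes of graphs have Assouad--Nagata dimension 2}, arXiv:2308.10377.

\bibitem{e} P. Erd\H{o}s, {\it Graph theory and probability}, Canad. J. Math. 11 (1959), 34--38.

\bibitem{fp} K. Fujiwara and P. Papasoglu, {\it Asymptotic dimension of planes and planar graphs}, Trans. Amer. Math. Soc. 374 (2021), 8887--8901.

\bibitem{gp} A. Georgakopoulos and P. Papasoglu, {\it Graph minors and metric spaces}, Combinatorica 45 (2025).

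\bibitem{g} M. Gromov, {\it Asymptotic invariants of infinite groups}, in: Geometric Group Theory, Vol. 2, Cambridge University Press, 1993.

\bibitem{h} R. Hickingbotham, {\it Induced minors, asymptotic dimension, and Baker's technique}, preprint, 2025.

\bibitem{himw} R. Hickingbotham, F. Illingworth, P. Micek and B. Walczak, {\it Asymptotic dimension of graphs excluding an induced or fat minor}, arXiv:2610.22495.

\bibitem{k} J. L. Kelley, {\it Hyperspaces of a continuum}, Trans. Amer. Math. Soc. 52 (1942), 22--36.

\bibitem{l1} C.-H. Liu, {\it Asymptotic dimension of minor-closed families and beyond}, arXiv preprint, July 2020.

\bibitem{l2} C.-H. Liu, {\it Assouad--Nagata dimension of minor-closed metrics}, arXiv:2308.12273.

\bibitem{w} H. Whitney, {\it Regular families of curves}, Ann. of Math. 34 (1933), 244--270.

\end{thebibliography}

\end{document}
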